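\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\bD}{\mathbf D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{The critical Moser-Trudinger inequality on log terminal varieties}
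\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Moser-Trudinger inequality for the complex Monge-Amp\`ere energy holds at the critical exponent $\frac{n+1}{n}\hvol^{1/n}$ near every log terminal point of an algebraic variety, whatever the dimension of the singular locus. We also obtain sharp Trudinger and Brezis-Merle inequalities, and Aubin's inequality with its optimal coefficient on log terminal projective varieties. The proof bounds weighted Bergman kernels from below by degenerating to K-semistable cones, uniformly along the strata of constant normalized volume.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a normal complex affine variety of dimension $n$ and let $\Omega\Subset X$ be an open set. We assume that $X$ is log terminal along $\overline\Omega$, and we fix there an adapted volume form $\mu$. Locally $\mu$ is a positive continuous multiple of $|\sigma|^{2/r}$, where $\sigma$ generates $rK_X$. When $\mu$ is Ricci-flat, K\"ahler-Einstein metrics of positive curvature in $\Omega$ arise from the Dirichlet problem for
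$$
(dd^c\f)^n=\frac{e^{-\gamma\f}\mu}{\int_\Omega e^{-\gamma\f}d\mu},\qquad dd^c=\tfrac{i}{2\pi}\partial\bar\partial .
$$

The variational study of this equation rests on the following inequality. Fix $\f_0\in PSH(\Omega)\cap C^0(\overline\Omega)$. Let $\mathcal T(\Omega)$ be the set of $\f\in PSH(\Omega)\cap C^0(\overline\Omega)$ with $\f\le\f_0$ in $\Omega$ and $\f=\f_0$ on $\partial\Omega$, and set
$$
E_\Omega(\f)=\frac1{n+1}\sum_{j=0}^n\int_\Omega(\f-\f_0)(dd^c\f)^j\wedge(dd^c\f_0)^{n-j}.
$$
The Moser-Trudinger inequality asks for a constant $C$ such that
\begin{equation}\tag{$MT_\gamma$}
\Big(\int_\Omega e^{-\gamma\f}d\mu\Big)^{1/\gamma}\le C\exp(-E_\Omega(\f))\qquad\text{for all }\f\in\mathcal T(\Omega).
\end{equation}

Suppose that $\Omega$ is a strongly pseudoconvex neighborhood of an isolated singularity $x$. Guedj and Trusiani \cite[Theorem A]{GT25} proved $(MT_\gamma)$ for $\gamma<\frac{n+1}{n}\alpha(X,\mu)$, where $\alpha(X,\mu)$ is a uniform integrability exponent. They showed that it fails for $\gamma>\frac{n+1}n\hvol(X,x)^{1/n}$, where $\hvol$ is the normalized volume of \cite{Li18}. Darvas and Zhang \cite{DZ26} recently closed the gap by proving that $\alpha(X,\mu)=\hvol(X,x)^{1/n}$.

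These results leave out the critical exponent itself, and they require the singularity to be isolated. Our main result removes both restrictions. Set
$$
\alpha:=\min_{x\in\overline\Omega}\hvol(X,x)^{1/n}.
$$

\begin{thmA}
The inequality $(MT_\gamma)$ holds for $\gamma=\frac{n+1}{n}\alpha$.

If $\Omega$ is strongly pseudoconvex, $\f_0=0$, and the minimum defining $\alpha$ is attained in $\Omega$, then it fails for every larger $\gamma$.
\end{thmA}

Since $\hvol$ is lower semicontinuous, $\alpha=\hvol(X,x)^{1/n}$ when $\Omega$ is a small neighborhood of $x$. The analytic setting of \cite{GT25} is included. Indeed, a compact subset of a Stein space with isolated singularities has a neighborhood biholomorphic to an open subset of an affine variety \cite{Lem95}. One takes for $\f_0$ the maximal psh extension of the boundary data, which changes the energy by a constant.

In $\C^n$ the subcritical inequality is due to \cite{BB22,GKY13}. The critical one was obtained very recently in \cite{DWWZ26}, by classifying the solutions of the equation on the ball. No such model is available here. The natural extremals live on a degeneration of $X$, and this degeneration may vary in moduli along the set where $\hvol$ is minimal.

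We also obtain the other classical forms of the inequality, which are proved for domains of $\C^n$ in \cite{DWWZ26}.

\begin{thmB}
Assume $\f_0=0$. For $0\not\equiv\f\in\mathcal T(\Omega)$ set $m(t)=\int_{\{\f<-t\}}(dd^c\f)^n$. There is $C$ independent of $\f$ such that
$$
\mu(\f<-t)\le C\exp\Big(-\alpha\int_0^tm(s)^{-1/n}ds\Big)\qquad\text{for all }t>0 .
$$
Moreover:
\begin{itemize}
\item[(i)] if $I=\int_\Omega(-\f)(dd^c\f)^n<\infty$, then $\int_\Omega\exp\big(\alpha I^{-1/n}|\f|^{1+1/n}\big)d\mu\le C$;
\item[(ii)] if $\int_\Omega(dd^c\f)^n\le1$, then $\int_\Omega e^{-\beta\f}d\mu\le C/(\alpha-\beta)$ for $0<\beta<\alpha$.
\end{itemize}
\end{thmB}

Both theorems follow from a global statement. Let $\omega$ be the Fubini-Study form, and let $E$ denote the Monge-Amp\`ere energy relative to $p\omega$, not divided by the volume.

\begin{thmC}
Let $Y\subset\PP^N$ be a normal projective variety, $Q\subset Y$ a compact set of log terminal points, and $\mu$ an adapted volume form near $Q$. Set $\Lambda=(1+\frac1n)^n\min_Q\hvol(Y,\cdot)$. For every large enough integer $p$ there is $C$ such that
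$$
\int_Qe^{-u}d\mu\le C\exp(-E(u)/\Lambda)
$$
for all bounded $p\omega$-psh functions $u\le0$ on $Y$.
\end{thmC}

For $Q=Y$ this is the inequality known as Aubin's ``hypoth\`ese fondamentale'' (see \cite{BB22}), with its optimal coefficient.

The proof goes by induction on the finitely many values of $\hvol$. Let $Z$ be the locus where $\hvol$ is smallest. At points of $Z$ we bound the Bergman kernel of $u$ from below by degenerating to a cone (Section \ref{sec:bergman}). The use of Bergman kernels along a degeneration comes from Berndtsson and Lempert \cite{BL16}. To make the bound uniform along $Z$, we need a lower bound for Ding functionals in families, in the presence of automorphisms (Section \ref{sec:ding}). Geodesic convexity then spreads the bound to a neighborhood of $Z$ whose size is exponentially small in the energy. Outside this neighborhood the inductive hypothesis suffices, because its constant grows only polynomially as one approaches $Z$ (Section \ref{sec:MT}).

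Our constants are not effective. We do not treat pairs with a boundary divisor, non-isolated germs that are not algebraic, or the solvability of the equation at the critical exponent.

\section{Preliminaries}

\subsection{Monge-Amp\`ere energy}\label{ssec:energy}

Let $Y\subset\PP^N$ be normal of dimension $n$ and let $\theta$ be a positive multiple of the Fubini-Study form. For a bounded $\theta$-psh function $u$ we write $\theta_u=\theta+dd^cu$ and
$$
E(u)=\frac1{n+1}\sum_{j=0}^n\int_Yu\,\theta_u^j\wedge\theta^{n-j}.
$$
We refer to \cite{GZ17,BBEGZ19} for the following facts. The energy is increasing, continuous along bounded monotone sequences, affine along geodesics, and concave:
\begin{equation}\label{eq:concave}
E(v)\le E(u)+\int_Y(v-u)\theta_u^n .
\end{equation}
Geodesics between bounded potentials are Lipschitz for the sup norm. By \cite{CGZ13}, every $\theta$-psh function on $Y$ is a decreasing limit of restrictions of smooth $\theta$-psh functions on $\PP^N$.

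Let $P(u,v)$ be the $\theta$-psh envelope of $\min(u,v)$. Then $d(u,v)=E(u)+E(v)-2E(P(u,v))$ is a distance, and $\int|u|\theta^n\le C_nd(u,0)$ \cite{Dar17}. The function $d(\cdot,v)$ is convex along a geodesic $u_t$, because $P(u_t,v)$ dominates the geodesic from $P(u_0,v)$ to $P(u_1,v)$.

\begin{lem}\label{lem:tail}
Let $\nu$ be a measure such that $\int e^{-au}d\nu\le C_0$ for all $\theta$-psh $u$ with $\sup u=0$. There is $M=M(n,a,\int\theta^n)$ such that $\nu(u<-t)\le C_0e^{-2t}$ whenever $u\le0$ is bounded, $E(u)\ge-R$ and $t\ge MR$.
\end{lem}

\begin{proof}
Let $K\subset\{u<-t\}$ be compact and non-pluripolar, with extremal function $V$, and put $m=\sup V$. Then $\nu(K)\le C_0e^{-am}$. Set $\kappa=\min(1,t/2m)$ and $w=\kappa(V-m)\in[-t/2,0]$. We have $K\subset\{u<w-t/2\}\subset\{u<-t/2\}$, so the comparison principle gives
$$
\kappa^n\int\theta^n\le\int_{\{u<-t/2\}}\theta_u^n\le2(n+1)R/t .
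$$
For $M$ large this forces $\kappa<\min(1,a/4)$, hence $m\ge2t/a$.
\end{proof}

\subsection{Bergman kernels}\label{ssec:chart}

We call $X=Y\cap\C^N$ a \emph{chart} if it is log terminal and $rK_X$ has a nowhere vanishing algebraic section $\sigma$. We then take $\mu=|\sigma|^{2/r}$ and $\ell=\log(1+|z|^2)$. For $p>0$ we let $\cH_p$ be the set of psh functions $\f=p\ell+u$ on $X$ with $u\le0$ bounded. Such a $u$ is $p\omega$-psh on $Y$, and we write $E(\f)=E(u)$. For a psh function $\f$ on $X$ we set
$$
K_\f(x)=\sup\Big\{|f(x)|^2;\ f\text{ holomorphic},\ \int_X|f|^2e^{-\f}d\mu\le1\Big\}.
$$

If $y_1,\dots,y_n$ are regular functions, then $(dy_1\wedge\dots\wedge dy_n)^{r}=J\sigma$ with $J$ regular. Hence the euclidean volume of $X$ is at most $Ce^{b\ell}\mu$ for some $b$. The mean value inequality on analytic sets gives
\begin{equation}\label{eq:growth}
|f|^2\le C_t\,e^{(t+b)\ell}\int_X|f|^2e^{-t\ell}d\mu ,
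\end{equation}
with $b$ independent of $t$. Thus all $\f\in\cH_p$ have the same finite dimensional Bergman space $\mathcal A_p$, it consists of polynomials, and
\begin{equation}\label{eq:trace}
\int_XK_\f\,e^{-\f}d\mu=\dim\mathcal A_p .
\end{equation}

We use two theorems on a Stein manifold, for top degree forms with values in a flat line bundle.
\begin{itemize}
\item \emph{Extension} \cite{Ohs88}. Let $s=(s_1,\dots,s_k)$ be holomorphic and submersive along $S=\{s=0\}$, and let $\f$ be psh. For every holomorphic form $f$ on $S$ there is a holomorphic form $F$, equal to $f\wedge ds$ along $S$, with $\int|F|^2e^{-\f}(1+|s|^2)^{-k-1}\le C_k\int_S|f|^2e^{-\f}$.
\item \emph{Convexity} \cite{Ber06,GZh15}. If $\f_\tau(x)$ is psh in $(x,\tau)$ and depends only on $|\tau|$, then $\log K_{\f_\tau}(x)$ is convex in $\log|\tau|$.
\end{itemize}
They apply to normal spaces after deleting a divisor containing the singular locus, the flat bundle being $-K$ with the metric defined by $\sigma$. Square integrable holomorphic functions extend back by normality. Convexity persists at the deleted points because $K$ is continuous in $x$.

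\subsection{Integrals in semialgebraic families}

Let $V_s\subset\PP^N$ be a flat family of $n$-dimensional varieties, with $s$ close to a given parameter. Decomposable forms span all $(n,n)$-forms. So there are finitely many linear projections $\pi_l$ to $\PP^n$, finite on the $V_s$, such that near these varieties every smooth $(n,n)$-form can be written as
\begin{equation}\label{eq:proj}
\sum_la_l\,\pi_l^*\omega^n,\qquad a_l\text{ smooth}.
\end{equation}
We refer to \cite{BCR98} for semialgebraic geometry.

\begin{lem}\label{lem:tame}
Let $F_a\ge0$ be a function on $V_{s(a)}$, semialgebraic jointly in the point and the parameter $a$. For every rational $q>1$ there is a semialgebraic function $\mathcal N(a)\in[0,\infty]$ with
$$
C^{-1}\|F_a\|_{L^1(\omega^n)}\le\mathcal N(a)\le C\|F_a\|_{L^q(\omega^n)} .
$$
\end{lem}

\begin{proof}
Summing $F_a$ over the fibers of the $\pi_l$ reduces us to Lebesgue measure on a cube. For a function $F\ge0$ on $[0,1]$ set $\mathcal N_1F=\sup_{t>0}t\,|\{F>t\}|^{1/q}$. Then $\frac{q-1}q\|F\|_1\le\mathcal N_1F\le\|F\|_q$. The length of a semialgebraic subset of $[0,1]$ depends semialgebraically on parameters, hence so does $\mathcal N_1F$. Apply $\mathcal N_1$ in each variable in turn.
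\end{proof}

\subsection{Stable degenerations}

The function $x\mapsto\hvol(X,x)$ is lower semicontinuous \cite{BlL21} and constructible \cite{Xu20}.

\begin{thm}\label{thm:stable}
Let $X$ be a chart and $x\in X$.
\begin{itemize}
\item[(i)] \cite{Blu18,Xu20,LX18,XZ21,XZ25} The normalized volume has a unique minimizer $v$ of log discrepancy $n$. The ring $\gr_v\cO(X)=\cR=\bigoplus_\lambda\cR_\lambda$ is finitely generated, and $W=\operatorname{Spec}\cR$ is a K-semistable Fano cone. The $\cR_\lambda$ are the weight spaces of a torus $T$, and the Reeb vector $\xi$ has weight $\lambda$ on $\cR_\lambda$. A homogeneous generator of $rK_W$ has weight $rn$, and
$$
\sum_{\lambda\le t}\dim\cR_\lambda\sim\hvol(X,x)\frac{t^n}{n^n\,n!}.
$$
\item[(ii)] \cite{Che24} Let $s\mapsto x_s$ be a morphism from a smooth connected variety $S$ to $X$ with $\hvol(X,x_s)$ constant. The valuation ideals of the minimizers $v_s$ are the restrictions of ideals $\mathfrak a_\lambda$ on $X\times S$ whose quotients are flat over $S$. The associated graded algebra is of finite type, and defines a $\Q$-Gorenstein family with $T$-action whose fibers are the cones $W_s$.
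\item[(iii)] \cite{LWX21,Li21} There is a $T$-equivariant special test configuration from $(W,\xi)$ to a K-polystable Fano cone $(W_0,\xi)$, and the latter carries a weak Ricci-flat K\"ahler cone metric.
\end{itemize}
\end{thm}

\subsection{Weighted solitons}\label{ssec:solitons}

Let $V$ be a $\Q$-Fano variety with an action of a torus $T$, and let $T_c$ be the compact part of $T$. Let $g$ be a smooth positive function on the moment polytope of $-K_V$. A $T_c$-invariant psh metric $\Phi$ on $-K_V$, with moment map $\mathbf m$, has a weighted Monge-Amp\`ere measure $g(\mathbf m)(dd^c\Phi)^n$. We normalize $g$ so that its mass is one.

Let $E_g$ be the primitive of this measure vanishing at a reference metric. It has the properties of $E$ listed around \eqref{eq:concave}, and its increments between ordered metrics are comparable to those of $E$. The Ding functional is
$$
\bD(\Phi)=-\log\int_Ve^{-\Phi}-E_g(\Phi).
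$$
A \emph{$g$-soliton} is a finite energy solution of $g(\mathbf m)(dd^c\Phi)^n=ce^{-\Phi}$. We say that $V$ \emph{degenerates} to $V'$ if $V'$ is the central fiber of a $T$-equivariant special test configuration for $V$.

\begin{thm}[\cite{BWN14,HL23}, see also {\cite[\S1]{Li21}}]\label{thm:soliton}
The functional $\bD$ is convex along geodesics, and its minimizers are the $g$-solitons. Assume that $V$ has a $g$-soliton. Then the group $H$ of automorphisms commuting with $T$ is reductive, and it acts transitively on the $g$-solitons modulo constants. If $V$ degenerates to a variety $V'$ with a $g$-soliton, then $V'\simeq V$ equivariantly.
\end{thm}

The last assertion is polystability, since the weighted Futaki invariant of $V'$ vanishes.

Now let $W$ be as in Theorem \ref{thm:stable}, with a homogeneous adapted measure $\mu_W$. Choose a primitive integral vector $\xi_0$ in the Reeb cone. Grade $\cR[w]$ by $\xi_0$, with $w$ of degree one, and set $\overline W=\operatorname{Proj}\cR[w]$. The $\C^*$-action on $W\times\C$ is free in codimension one. So $\overline W$ is $\Q$-Fano, and $-K_{\overline W}=\cO(a_0)$, where $a_0$ is the degree of the volume form of $W\times\C$.

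A metric on $-K_{\overline W}$ is a function $\Phi$ on $(W\times\C)\setminus0$ with $\Phi(t\,\cdot)=\Phi+a_0\log|t|^2$. The integral $\int e^{-\Phi}$ is a fixed multiple of the volume of $\{\Phi<0\}$ for $\mu_W\otimes dA$. If $\cR_\lambda w^j\subset H^0(-kK_{\overline W})$, then $(\lambda+j)/k$ is the value of a positive affine function $l$ at the corresponding point of the moment polytope. We take $g=c\,l^{-n-2}$.

\begin{coro}\label{cor:soliton}
$\overline W$ degenerates to a variety with a $g$-soliton.
\end{coro}

\begin{proof}
It degenerates to $\overline W_0$. The product $W_0\times\C$ has a Ricci-flat cone metric with Reeb vector $(\xi,1)$. Such metrics correspond to $g$-solitons on the quotient $\overline W_0$, for exactly this weight. This correspondence is due to \cite{AC21,AJL23}; see \cite[\S2]{Li21} for singular cones.
\end{proof}

\section{The Ding functional in families}\label{sec:ding}

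This section is devoted to the following uniform bound.

\begin{thm}\label{thm:ding}
Let $\mathcal V\to B$ be a $\Q$-Gorenstein family of $\Q$-Fano varieties with fiberwise $T$-action over a smooth base. Take as reference a continuous $T_c$-invariant metric on $-K_{\mathcal V/B}$ which is psh on the fibers. If $V_{b_0}$ degenerates to a variety $V_o$ with a $g$-soliton, then $\inf\bD$ is uniformly bounded below on the fibers near $b_0$.
\end{thm}

For $g=1$ and a K-stable central fiber, see Pan and Trusiani \cite{PT25}. Our compactness lemmas follow \cite{DGG23,PT25}, and the use of geodesics is close in spirit to \cite{DR17}. The additional difficulty is that the automorphisms of $V_o$ move the nearby fibers.

\subsection{A slice}

For $m$ divisible enough, we embed the fibers near $b_0$ and those of the test configuration by $|-mK|$. We do so $T$-equivariantly, in the projective space $\PP^N$ dual to $H^0(V_o,-mK)$. Let $G$ be the centralizer of $T$ in $GL_{N+1}$.

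The varieties embedded in this way are parametrized by a $G$-invariant locally closed subset $\mathcal Z$ of the Hilbert scheme. Its universal family is $\Q$-Gorenstein, with $\cO(1)\simeq-mK$ locally on $\mathcal Z$ (see \cite{BLX22}). The point $o=[V_o]$ lies in the closure of the orbit of $[V_{b_0}]$. A bounded change of reference changes $\inf\bD$ by a bounded amount, so it suffices to prove the bound near $o$.

The reductive group $H\subset G$ of Theorem \ref{thm:soliton} fixes $o$. In the Pl\"ucker space it acts linearly on an affine chart centered at $o$. Let $\mathbf N$ be an invariant complement to the tangent space of $G\cdot o$ in this chart, and set $S=\mathcal Z\cap\mathbf N$. By the implicit function theorem, $o$ is isolated in $S\cap G\cdot o$, and every point of $\mathcal Z$ near $o$ is a small translate of a point of $S$ near $o$. We may therefore work over $S$. By reductivity, we can shrink $S$ to an invariant affine neighborhood of $o$ over which $\cO(1)\simeq-mK$ holds $H$-equivariantly.

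Fix a maximal compact subgroup $H_c$ and $H_c$-invariant hermitian norms. In this section $\omega$ is the Fubini-Study form divided by $m$, and $\mu_s=f_s\omega^n$ is the measure on $V_s$ defined by the Fubini-Study metric. The set $S_\varrho=S\cap\{|s|\le\varrho\}$ is compact for small $\varrho$; we decrease $\varrho$ when needed. A \emph{potential} on $V_s$ is a bounded $T_c$-invariant $\omega$-psh function. We set
$$
\bD_s(u)=-\log\int_{V_s}e^{-u}d\mu_s-E_{g,s}(u),\qquad
\bJ_s(u)=\frac{\int_{V_s}u\,\omega^n}{\int_{V_s}\omega^n}-E_{g,s}(u).
$$

For $h\in H$ put $u_h=\frac1m\log(|hz|^2/|z|^2)$ and $b(s,h)=E_{g,s}(u_h)$. The map $u\mapsto h^*u+u_h$ identifies the potentials on $V_{hs}$ with those on $V_s$. We call it \emph{transport}. It preserves geodesics, $d$ and the sup distance, and
\begin{equation}\label{eq:transport}
\bD_s(h^*u+u_h)=\bD_{hs}(u)-b(s,h).
\end{equation}

\subsection{Compactness}

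\begin{lem}\label{lem:compact}
Let $s_j\to s$ in $S_\varrho$, and let $u_j$ be potentials on $V_{s_j}$ with $\sup u_j=0$ and $\bJ_{s_j}(u_j)\le R$. Then $E(u_j)$ is bounded. A subsequence converges, in $L^1_{loc}$ near the regular points of $V_s$, to a function $u$ of finite energy. Along it,
$$
\int e^{-u_j}d\mu_{s_j}\to\int e^{-u}d\mu_s,\qquad\limsup E_{g,s_j}(u_j)\le E_{g,s}(u),
$$
and $\int u_j\eta\to\int u\,\eta$ for every smooth $(n,n)$-form $\eta$ on $\PP^N$.
\end{lem}

\begin{proof}
\emph{Step 1: the $f_s$ are bounded in some $L^q(\omega^n)$, $q>1$.}
Locally $f_s^{-m}\simeq\sum|J_i|^2$, where the $J_i$ are regular functions on the total space. Let $\mathfrak j$ be the ideal they generate. Choose a rational $q>1$ such that $(V_o,\mathfrak j^c)$ is klt for $c=(q^2-1)/m$.

Pull the family back to a smooth curve through $o$. By inversion of adjunction, the total space with boundary $V_o+\mathfrak j^c$ is plt near $V_o$. Hence the fiber integrals $\int f_s^{q^2}\omega^n\simeq\int|\mathfrak j|^{-2c}d\mu_s$ stay bounded, as one checks in coordinates on a log resolution (compare \cite{DGG23}).

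Apply Lemma \ref{lem:tame} to $F_s=f_s^q$. If $\mathcal N$ were unbounded near $o$, the curve selection lemma would give a curve through $o$ along which it is unbounded. We have just excluded this.

\emph{Step 2: $\int e^{-au}(\omega^n+\mu_s)\le C$ for all $s\in S_\varrho$ and all $\omega$-psh $u$ with $\sup u=0$.}
Take an arbitrary sequence of such functions $u_j$, with $s_j\to s$. Let $\pi$ be one of the projections in \eqref{eq:proj}. Write $\omega=\pi^*\omega+dd^c\rho$ with $\rho$ smooth, and put $v_j=u_j+\rho$.

The maximum of $v_j$ over the fibers of $\pi$ is $\omega$-psh on $\PP^n$ and has bounded supremum, so it is bounded in $L^1$. Hence no subsequence of $u_j$ tends uniformly to $-\infty$ above a ball over which $\pi|_{V_s}$ is \'etale. The regular locus of $V_s$ is connected, so $(u_j)$ is relatively compact in $L^1_{loc}$ there.

The sums $\operatorname{tr}v_j$ over the fibers of $\pi$ therefore form a relatively compact family of quasi-psh functions on $\PP^n$. We have $v_j\ge(\operatorname{tr}v_j)\circ\pi-C$. Skoda's uniform integrability theorem now bounds $\int e^{-au_j}\pi^*\omega^n$, with $a$ depending only on the degree. This proves the claim for $\omega^n$. For $\mu_s$, use Step 1 and H\"older's inequality.

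\emph{Step 3.}
By Step 2 and $\bJ\le R$, the energies $E(u_j)$ are bounded. By Lemma \ref{lem:tail} the $e^{-u_j}$ are uniformly integrable. Small neighborhoods of the singular locus of $V_s$ have uniformly small mass, so all the integrals converge.

Let $w\ge u$ be the restriction of a smooth invariant $\omega$-psh function on $\PP^N$. The weighted form of \eqref{eq:concave}, applied at $w$, gives $\limsup E_{g,s_j}(u_j)\le E_{g,s}(w)$. Let $w$ decrease to $u$.
\end{proof}

In particular, $\bD_s$ is bounded below on $\{\bJ_s\le R\}$, uniformly in $s\in S_\varrho$. Also $\bD_s(w)$ and $\bJ_s(w)$ are continuous in $s$ when $w$ is smooth on $\PP^N$.

\subsection{The energy cocycle}

\begin{lem}\label{lem:cocycle}
There is $C$ such that $|b(s,h)|\le C$ whenever $s$ and $hs$ belong to $S_\varrho$.
\end{lem}

\begin{proof}
We have $b(s,h_1h_2)=b(h_2s,h_1)+b(s,h_2)$, and $b(s,\cdot)$ vanishes on $H_c$. By the Cartan decomposition we may assume $h=e^\eta$, where $\eta$ lies in the real part $\mathfrak t$ of the Lie algebra of a fixed maximal torus. Then
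$$
b(s,e^\eta)=\int_0^1\beta_\eta(e^{t\eta}s)\,dt,\qquad\beta_\eta(s)=\int_{V_s}\vartheta_\eta\,g(\mathbf m)\,\omega^n ,
$$
where the Hamiltonian $\vartheta_\eta$ is linear in $\eta$. The path $e^{t\eta}s$ stays in $S_\varrho$, since its norm is convex in $t$.

The function $\beta_\eta$ is H\"older continuous on $S_\varrho$. Indeed, by \eqref{eq:proj} it is a sum of integrals over $\PP^n$ of traces of smooth functions. The fiber of $\pi_l|_{V_s}$ over a point is a continuous semialgebraic function of $s$ and the point, hence a H\"older one.

The character $b(o,\cdot)$ is trivial, by \eqref{eq:transport} and because $\bD_o$ is bounded below. So $\beta_\eta(o)=0$. If $s$ is fixed by a subtorus whose Lie algebra contains $\eta$, then $\beta_\eta(s)$ is determined by a Duistermaat-Heckman measure. It is thus locally constant on the fixed locus, and vanishes on the part of that locus in $S_\varrho$. Only finitely many subtori will occur.

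Write $s=\sum s_i$ according to the weights $\chi_1,\dots,\chi_k$ of $\mathfrak t$ on $\mathbf N$, ordered so that $|s_1|\ge\dots\ge|s_k|$. Put $\mathfrak t_0=\mathfrak t$ and $\mathfrak t_i=\ker\chi_1\cap\dots\cap\ker\chi_i$. Decompose $\eta=\eta_1+\dots+\eta_{k+1}$, with $\eta_i\in\mathfrak t_{i-1}\cap\mathfrak t_i^\perp$ for $i\le k$ and $\eta_{k+1}\in\mathfrak t_k$. Then $\beta_{\eta_{k+1}}(s)=0$, and $|\eta_i|\le C\sum_{l\le i}|\chi_l(\eta)|$ for $i\le k$.

By the \L ojasiewicz inequality, the distance from $s$ to the fixed locus of $\mathfrak t_{i-1}$ in $S_\varrho$ is at most a constant times a positive power of $|s_i|$. So $|\beta_{\eta_i}(s)|\le C|\eta_i||s_i|^\kappa$ for some $\kappa>0$. Summing, we get an estimate independent of the ordering:
$$
|\beta_\eta(s)|\le C\sum_l|\chi_l(\eta)|\,|s_l|^\kappa .
$$
Finally, $\int_0^1|\chi_l(\eta)|\,|e^{t\chi_l(\eta)}s_l|^\kappa dt\le\varrho^\kappa/\kappa$.
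\end{proof}

\subsection{Proof of Theorem \ref{thm:ding}}

Let $u_o$ be a soliton on $V_o$ and $R_o=\bJ_o(u_o)$. We say that a potential $u$ on $V_s$ belongs to $\cU(R)$ if, for some $h\in H$ with $hs\in S_\varrho$, its transport to $V_{hs}$ satisfies $\bJ_{hs}<R$. We call $u$ \emph{$\e$-critical} if
$$
\bD_s(v)\ge\bD_s(u)-\e(1+d(u,v))\quad\text{for every potential }v .
$$
This notion is invariant under transport and under addition of constants.

\smallskip
\noindent\emph{Step 1. There is $\e>0$ such that, for $s$ near $o$, every $\e$-critical element of $\cU(R_o+2)$ belongs to $\cU(R_o+1)$.}

Otherwise we find $s_j\to o$, points $s_j'=h_js_j\to s'$ in $S_\varrho$, and $\e_j$-critical potentials $u_j\notin\cU(R_o+1)$ on $V_{s'_j}$. Here $\e_j\to0$, $\sup u_j=0$ and $\bJ(u_j)<R_o+2$. Let $u$ be a limit given by Lemma \ref{lem:compact}. If $w$ is a smooth invariant $\omega$-psh function on $\PP^N$, then $d(u_j,w)$ is bounded. Hence
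$$
\bD_{s'}(w)\ge\limsup\bD_{s_j'}(u_j)\ge\liminf\bD_{s_j'}(u_j)\ge\bD_{s'}(u).
$$
Taking the infimum over $w$ shows that $u$ is a soliton on $V_{s'}$, and that the weighted energies of the $u_j$ converge to that of $u$.

Every $H$-invariant polynomial takes the same value at $s'$ and at $o$. By the Hilbert-Mumford criterion there is a one-parameter subgroup $\lambda$ of $H$ with $\lambda(t)s'\to o$. Thus $V_{s'}$ degenerates to $V_o$, and Theorem \ref{thm:soliton} gives $s'\in G\cdot o$. Since $o$ is isolated in $S\cap G\cdot o$, it follows that $s'=o$.

By uniqueness, $u=h^*u_o+u_h+c$ for some $h\in H$. Transport $u_j$ to $V_{hs_j'}$. We have $hs'_j\to o$, and the resulting functions converge to $u_o+c$ together with their weighted energies. So their $\bJ$-functionals tend to $R_o$, a contradiction.

\smallskip
\noindent\emph{Step 2. A minimizing path of $\e$-critical potentials.}

Put $\e'=\e/3$. Choose a smooth invariant $\omega$-psh function $w$ on $\PP^N$ with $\bD_o(w)<\min\bD_o+\e'$ and $\bJ_o(w)<R_o+1$. For $s$ near $o$ define
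$$
F(t)=\inf\{\bD_s(v);\ d(v,w)\le t\}.
$$
The functional $\bJ_s$ is bounded on these balls, uniformly in $s$. By Lemma \ref{lem:compact}, $F$ is finite and $F(0)-F(1)\le\e'$ for $s$ near $o$. Since $\bD_s$ and $d(\cdot,w)$ are convex along geodesics, $F$ is convex and nonincreasing. Therefore
$$
F(t)-F(t')\le\e'(1+t'-t)\qquad\text{for }t\le t'.
$$

Let $v_0=w$, and choose $v_i$ with $d(v_i,w)\le i$ and $\bD_s(v_i)\le F(i)+\e'$. A point $u$ on the geodesic from $v_i$ to $v_{i+1}$ satisfies $d(u,w)\le i+1$ and $\bD_s(u)\le F(i)+\e'$. For any potential $v$ we get
$$
\bD_s(v)\ge F(i+1+d(u,v))\ge\bD_s(u)-\e'(3+d(u,v)).
$$
So $u$ is $\e$-critical.

The concatenation of these geodesics starts in $\cU(R_o+1)$. Move along it by steps of sup norm less than $1/2$. Each step changes $\bJ$ by less than $1$, so by Step 1 we never leave $\cU(R_o+1)$. By \eqref{eq:transport} and Lemmas \ref{lem:compact} and \ref{lem:cocycle}, we have $\bD_s(v_i)\ge-C$ with $C$ independent of $s$ and $i$. Since $F(i)\to\inf\bD_s$, the theorem follows. \qed

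\section{Lower bound for the Bergman kernel}\label{sec:bergman}

Let $X$ be a chart, and set $\Lambda(x)=(1+\frac1n)^n\hvol(X,x)$. We now establish a pointwise form of the critical inequality.

\begin{prop}\label{prop:point}
There is $p_0=p_0(X)$ with the following property. Let $p\ge p_0$ be rational, and let $Q$ be a compact subset of a level set $Z=\{\Lambda(x)=\Lambda\}$. Then there is $c>0$ such that
$$
K_\f(x)\ge c\exp(E(\f)/\Lambda)\qquad\text{for all }x\in Q,\ \f\in\cH_p .
$$
\end{prop}

\subsection{The family of cones}

The set $Z$ is locally closed. Apply Theorem \ref{thm:stable}(ii) to a resolution of each of its components, and cover these by finitely many affine open sets $S$. It suffices to prove the estimate at $x_s$, locally uniformly in $s\in S$.

Choose homogeneous generators $y_i$ of the graded algebra, of weights $\lambda_i>0$, with lifts $\tilde y_i\in\mathfrak a_{\lambda_i}\subset\cO(X\times S)$. There are finitely many level sets. So we can choose $p_0$ such that, for $p\ge p_0$ and locally uniformly in $s$,
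\begin{equation}\label{eq:p0}
|\tilde y_i|^2\le C\exp\Big(\frac{\lambda_i}{n+1}\,p\ell\Big).
\end{equation}

Fix $s$, and write $x,v,W$ for $x_s,v_s,W_s$. Let $\ini f\in\cR_{v(f)}$ be the initial form of $0\ne f\in\cO(X)$. Given finitely many such $f$, we construct a degeneration of $X$ to $W$.

Complete the $\tilde y_i$ to generators of $\cO(X)$ vanishing at $x$. The ideal of $W$ is then the initial ideal of that of $X$ for the weight $\xi$. Choose polynomials in the ideal of $X$ whose initial forms generate the ideal of $W$. Choose also polynomial representatives of the $f$ whose initial forms represent the $\ini f$. A rational vector $\xi'\in\operatorname{Lie}T$ close to $\xi$ gives the same initial forms. It gives the same initial ideal, since the ideal of $W$ is prime and the dimensions agree.

Rescale $\xi'$ to be integral, and let $\xi'(f)$ be the weight of $\ini f$. The associated Gr\"obner degeneration $\tau:\mathcal X\to\C$ equals $X\times\C^*$ over $\C^*$, and its central fiber is $W$. It is therefore normal, and the origin defines a section through $x$. Each $\tau^{-\xi'(f)}f$ is regular on $\mathcal X$ and restricts to $\ini f$ on $W$.

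We may assume that $y_1,\dots,y_n$ are algebraically independent on the fibers near $s$. Write $(d\tilde y_1\wedge\dots\wedge d\tilde y_n)^r=J\sigma$ with $J\in\cO(X\times S)$, and include $J_s$ among the functions $f$. For a suitable integer $b$, the relative form $\tau^{-b}\sigma$ has neither zeros nor poles on $\mathcal X$, and it restricts on $W$ to
$$
\sigma_s=(dy_1\wedge\dots\wedge dy_n)^r/\ini J_s .
$$
So $\sigma_s$ is a homogeneous generator of $rK_W$. Its weight is $rn$, hence $v_s(J_s)$ is a constant $\lambda$. By flatness $J\in\mathfrak a_\lambda$, so $\sigma_s$ depends holomorphically on $s$. We take $\mu_W=|\sigma_s|^{2/r}$.

On $\overline W$ we use the reference metric $\Phi_{\mathcal B}$ whose domain $\{\Phi_{\mathcal B}<0\}$ is $\mathcal B=\{|y_i|<2,\ |w|<1\}$. By Corollary \ref{cor:soliton} and Theorem \ref{thm:ding},
\begin{equation}\label{eq:cone}
\int_{\overline W}e^{-\Phi}\le C\exp(-E_g(\Phi))
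\end{equation}
for all bounded invariant psh metrics $\Phi$, with $C$ locally uniform in $s$.

\subsection{Degenerating the kernel}

Fix $\f\in\cH_p$. Consider the pairs $(f,k)$, with $0\ne f\in\cO(X)$ and $k>0$ real, such that
$$
|f|^2\le e^{k\f}\quad\text{and}\quad v(f)\le(n+1)k .
$$
For a finite set $F$ of such pairs, let
$$
\Delta_F=\big\{|\ini f|\,|w|^{(n+1)k-v(f)}<1\text{ for all }(f,k)\in F\big\}\subset W\times\C .
$$
We always include in $F$ a pair $(c,1)$ and the pairs $(c\tilde y_i,\lambda_i/(n+1))$ with $c>0$ small, as \eqref{eq:p0} allows. Then $\Delta_F$ is bounded, and $\Delta_F=\{\Phi_F<0\}$ for a continuous invariant psh metric $\Phi_F$ on $-K_{\overline W}$.

\begin{lem}\label{lem:degen}
$K_\f(x)\ge c\exp E_g(\Phi_F)$, with $c>0$ independent of $\f$ and $F$ and locally uniform in $s$.
\end{lem}

\begin{proof}
Use the degeneration adapted to the functions in $F$. The function
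$$
\Psi=\max_F\,k^{-1}\log|\tau^{-\xi'(f)}f|^2
$$
is psh on $\mathcal X$. It is at most $\f$ on the fiber $\tau=1$, and it restricts on $W$ to $\psi=\max_Fk^{-1}\log|\ini f|^2$.

For $\tau\ne0$, let $K_\tau$ be the Bergman kernel at $x$ for the measure $e^{-\Psi}|\tau^{-b}\sigma|^{2/r}$ on the fiber over $\tau$. The function $\log K_\tau$ is convex in $\log|\tau|$. Near the origin of $\mathcal X$, these measures dominate a fixed multiple of the euclidean volume of the fibers. By the mean value inequality, $K_\tau$ is thus bounded as $\tau\to0$. It follows that $K_\tau\le K_1\le K_\f(x)$ for $|\tau|\le1$.

Extend the function $1$ from $W$ to a function $h$ on $\{|\tau|<1\}$ with squared norm at most $C_1\int_We^{-\psi}d\mu_W$. The mean value inequality along the section through $x$ gives
$$
\pi\le\int_{|\tau|<1}|h(x,\tau)|^2dA(\tau)\le C_1'\,K_\f(x)\int_We^{-\psi}d\mu_W ,
$$
where $C_1'$ is an absolute constant.

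Substitute $y=|w|^\xi y'$, so that $d\mu_W(y)=|w|^{2n}d\mu_W(y')$. The domain $\Delta_F$ becomes $\{|w|^{2(n+1)}e^{\psi(y')}<1\}$. Its volume is therefore $\frac\pi{n+1}\int_We^{-\psi}d\mu_W$. We conclude by \eqref{eq:cone}.
\end{proof}

\subsection{Energies and volumes of balls}

For two norms on a finite dimensional complex vector space, set
$$
\delta(N,N')=\log\frac{\operatorname{vol}\{N'\le1\}}{\operatorname{vol}\{N\le1\}} .
$$
Let $\Phi,\Phi'$ be continuous psh metrics on an ample line bundle $L$, and let $N_{k\Phi}$ be the sup norm on $H^0(kL)$. By \cite{BB10},
\begin{equation}\label{eq:BB}
\delta(N_{k\Phi},N_{k\Phi'})=-\frac{k^{n+1}}{n!}\big(E(\Phi)-E(\Phi')+o(1)\big).
\end{equation}

There is a weighted version for invariant metrics \cite{BWN14}. If $\delta_\chi$ is the contribution of the weight space $\chi$ and $G$ is continuous, then \eqref{eq:BB} holds for $\sum_\chi G(\chi/k)\delta_\chi$ and $E_G$. We recall why this remains true on a singular variety. One may take the metrics smooth and positive, and use $L^2(\omega^n)$ norms. After differentiating along a segment of metrics, one needs the Bergman measures $B_\chi$ of the weight spaces to satisfy
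$$
n!\,k^{-n}\sum_\chi G(\chi/k)B_\chi\to G(\mathbf m)(dd^c\Phi)^n .
$$
For $G=1$ this is \cite{BBWN11}. If $\rho=|s|^2e^{-k\Phi}$ with $s$ of weight $\chi$, the derivative of $\rho$ along a real generator $\eta$ of $T$ is $2\langle\chi-k\mathbf m,\eta\rangle\rho$. Integrating by parts gives $\int|\chi/k-\mathbf m|^2\rho\,\omega^n\le Ck^{-1}\int\rho\,\omega^n$, and the general case follows.

Fix a sufficiently divisible integer $m_0$. We only consider the pairs $(\lambda,j)$ for which $\cR_\lambda w^j$ has degree in $m_0\N$. Let $\Phi$ be a continuous invariant psh metric on $-K_{\overline W}$. Let $\delta_{\lambda,j}$ be the value of $\delta$ on $\cR_\lambda w^j$ for the sup norms over $\{\Phi<0\}$ and over $\mathcal B$.

\begin{lem}\label{lem:det}
We have
$$
-E_g(\Phi)=\lim_{t\to\infty}\ \sum_{\lambda+j\le t}\delta_{\lambda,j}\ \Big/\sum_{\lambda+j\le t}\frac{\lambda+j}{n+1}\dim\cR_\lambda .
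$$
\end{lem}

\begin{proof}
We have $|\delta_{\lambda,j}|\le C(\lambda+j)\dim\cR_\lambda$. So we can approximate the indicator function of $[0,1]$ by continuous cutoffs $\zeta$. Apply the weighted form of \eqref{eq:BB} to $H^0(-kK_{\overline W})$ with $G=\zeta(kl/t)$, and sum over $k$. Since $\int_0^\infty u^{n+1}\zeta(ul)\,du$ is a constant multiple of $l^{-n-2}$, the limit exists and equals $-cE_g(\Phi)$, with $c$ independent of $\Phi$.

To compute $c$, take for $\{\Phi<0\}$ the image of $\mathcal B$ under the time $a$ flow of $(\xi,1)$. The quotient then equals $2a(n+1)$, and $\log\int e^{-\Phi}$ has increased by $2a(n+1)$. Now $E_g(\Phi)$ is linear in $a$, and \eqref{eq:cone} holds for every real $a$. Hence $-E_g(\Phi)=2a(n+1)$ and $c=1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:point}}

By decreasing approximation we may assume that $\f-p\ell$ is continuous on $Y$.

The metrics $\Phi_F$ increase with $F$, and Lemma \ref{lem:degen} bounds $E_g(\Phi_F)$ from above. So they are uniformly bounded. Let $\Phi_\infty$ be their regularized supremum. By Choquet's lemma and monotone continuity, $K_\f(x)\ge c\exp E_g(\Phi_\infty)$. It remains to show that
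\begin{equation}\label{eq:goal}
-E_g(\Phi)\le-E(\f)/\Lambda+C
\end{equation}
for every continuous invariant psh metric $\Phi\ge\Phi_\infty$, with $C$ locally uniform in $s$. Below, $x$, $\f$ and $\Phi$ are fixed while $k\to\infty$ in $\frac{m_0}{n+1}\N$. Only the constants $C$ have to be uniform.

Filter $H^0(Y,\cO(kp))$ by $v$. Let $\gr N_{k\f}$ and $\gr N_{kp\ell}$ be the quotient norms on the graded pieces. Approximating by hermitian norms, we see that $\delta$ is additive over the graded pieces up to $O(k^n\log k)$. Each piece contributes a nonnegative amount, since $\f\le p\ell$.

Let $\lambda\le(n+1)k$ and $f\in\cR_\lambda$. By Cartan's theorem B and the open mapping theorem, $f$ is the restriction of a polynomial of weight $\lambda$ in the $y_i$ whose coefficients are at most $C_x\sup_{\mathcal B}|f|$. Substitute $\tilde y_i$ for $y_i$ and use \eqref{eq:p0}. This shows that the graded piece of weight $\lambda$ is all of $\cR_\lambda$, and that
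$$
\gr N_{kp\ell}(f)\le e^{Ck+o(k)}\sup_{\mathcal B}|f| .
$$

Let $j=j(\lambda,k)$ be the smallest allowed exponent with $j\ge(n+1)k-\lambda$. It exceeds this bound by less than $m_0$. The set $\{\Phi<0\}$ is bounded and lies in every $\Delta_F$. Hence
$$
\sup_{\{\Phi<0\}}|fw^j|\le O(1)\,\gr N_{k\f}(f).
$$
By Theorem \ref{thm:stable}(i), $\sum_{\lambda\le(n+1)k}\dim\cR_\lambda\sim\Lambda k^n/n!$. Combining these estimates with \eqref{eq:BB} on $Y$, we get
$$
\sum_{\lambda\le(n+1)k}\delta_{\lambda,j(\lambda,k)}\le\Big(-\frac{E(\f)}\Lambda+C+o(1)\Big)\sum_{\lambda\le(n+1)k}k\dim\cR_\lambda .
$$

Now sum over $k$. We have $k=\frac{\lambda+j}{n+1}+O(1)$. Every allowed pair $(\lambda,j)$ occurs exactly once, except for some pairs with $j<m_0$. These contribute $O(t^{n+1})$ to the sums in Lemma \ref{lem:det}, whose denominator has order $t^{n+2}$. That lemma therefore gives \eqref{eq:goal}. \qed

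\section{The critical inequality}\label{sec:MT}

We prove Theorem C in this section. The set $Q$ is covered by finitely many compact subsets of charts, for Veronese embeddings of $Y$. Changing the reference metric by a bounded function changes the energy by $O(1)$. So we can work in one chart $X$.

Let $\Lambda_1>\Lambda_2>\cdots$ be the finitely many values of $\Lambda(x)$. The sets $U_i=\{\Lambda(x)\ge\Lambda_i\}$ are Zariski open. We prove the following by induction on $i$.

\smallskip
\noindent $(S_i)$\quad\emph{For every rational $p\ge p_0$ and every compact $Q\subset U_i$, there is $C$ such that $\int_Qe^{-\f}d\mu\le C\exp(-E(\f)/\Lambda_i)$ for all $\f\in\cH_p$.}
\smallskip

Fix $i$, $p$ and $Q$. We may assume that $Q$ is semialgebraic and meets $Z=U_i\setminus U_{i-1}$, where $U_0=\emptyset$. Write $\Lambda=\Lambda_i$, $R=-E(\f)$ and
$$
Q_\delta=\{x\in Q;\ \operatorname{dist}(x,Z\cap Q)\ge\delta\},\qquad0<\delta\le1.
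$$
This is a compact subset of $U_{i-1}$. The measure $\mu|_Q$ has density in $L^q(\omega^n)$ for some $q>1$, so Lemma \ref{lem:tail} applies to it. In particular $\int_Qe^{-\f}d\mu$ is bounded when $R$ is, and we may assume that $R$ is large.

\subsection{Near the minimal stratum}

\begin{prop}\label{prop:near}
For every $a>0$ there is $C_a$ such that $\int_{Q\setminus Q_\delta}e^{-\f}d\mu\le C_ae^{R/\Lambda}$ for $\delta=e^{-aR}$.
\end{prop}

\begin{proof}
Let $x\in Q\setminus Q_\delta$, and choose $x_0\in Z\cap Q$ with $|x-x_0|<e^{-aR}$. Let $(\f_t)$ be the geodesic from $p\ell$ to $\f$. Then $\f_t\in\cH_p$ and $E(\f_t)=-tR$. The function
$$
h(t)=\log K_{\f_t}(x)+tR/\Lambda
$$
is convex, and $h(0)\le C$.

The unit ball of $\mathcal A_p$ for the weight $\f_t$ lies in the unit ball for the weight $p\ell$. So $K_{\f_t}^{1/2}$ is Lipschitz on $Q$ with a uniform constant. Take $t=\min(1,a\Lambda)$. By Proposition \ref{prop:point} at $x_0$,
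$$
K_{\f_t}(x)^{1/2}\ge c\,e^{-tR/2\Lambda}-Ce^{-aR}\ge\tfrac c2\,e^{-tR/2\Lambda}
$$
for $R$ large. Thus $h(t)\ge-C$, and convexity gives $h(1)\ge-C/t$.

We have shown that $K_\f\ge c_ae^{-R/\Lambda}$ on $Q\setminus Q_\delta$. The result follows from \eqref{eq:trace}.
\end{proof}

\subsection{Away from the minimal stratum}

\begin{prop}\label{prop:far}
Assume $(S_{i-1})$. There are $\Lambda'>\Lambda$, $A>0$ and $C$ such that
$$
\int_{Q_\delta}e^{-\f}d\mu\le C\delta^{-A}e^{R/\Lambda'}\qquad\text{for all }0<\delta\le1 .
$$
\end{prop}

We first reduce to a finite dimensional family of weights by Bergman approximation and H\"older's inequality, as in \cite{DK01,Zha24}. Within that family the constants grow polynomially.

\begin{proof}
By Lemma \ref{lem:tail}, the set $\{\f<p\ell-MR\}$ contributes $O(1)$ to the integral. Replacing $\f$ by $\max(\f,p\ell-MR)$, we may assume
$$
-MR\le\f-p\ell\le0,\qquad E(\f)\ge-R .
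$$
Fix a large integer $k$. Constants $C_k$ may depend on $k$, while constants $C$ do not.

\smallskip
\noindent\emph{Step 1: approximation.}
Let $(f_j)$ be an orthonormal basis of the Bergman space of $k\f+(n+1)\ell$. By \eqref{eq:growth}, $\sum|f_j|^2\le C_ke^{d_k\ell}$ for an integer $d_k$ with $0\le d_k-kp\le C$.

Choose $n$ coordinates that are generically \'etale on $X$, with Jacobian $J$ as in \S\ref{ssec:chart}. Apply the extension theorem to the fiber of these coordinates through a general point, with data supported at that point. This gives
\begin{equation}\label{eq:lower}
\sum|f_j|^2\ge c\,|J|^{2/r}e^{k\f-(n+1)\ell}.
\end{equation}

Let $\mathbf s$ be a basis of $H^0(Y,\cO(d_k))$ and $p_k=d_k/k$. Set
$$
\psi=\frac1k\log\Big(\sum|f_j|^2+e^{-kMR}|\mathbf s|^2\Big)-C_k ,
$$
where $C_k$ is chosen so that $\psi\in\cH_{p_k}$. Then $\psi=\psi_\mathbf g:=\frac1k\log|\mathbf g\,\mathbf s|^2$ for an invertible matrix $\mathbf g$. Moreover $\psi-p_k\ell\ge-MR-C_k$ and $\int_Qe^{k(\psi-\f)}d\mu\le C_k$. With $\kappa=k/(k-1)$, H\"older's inequality gives
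\begin{equation}\label{eq:holder}
\int_{Q_\delta}e^{-\f}d\mu\le C_k\Big(\int_{Q_\delta}e^{-\kappa\psi}d\mu\Big)^{1/\kappa}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the energy of $\psi$.}
Let $\tilde\f=\f+(p_k-p)\ell\in\cH_{p_k}$. Since $|\f-p\ell|\le MR$, we have $-E(\tilde\f)\le(1+C/k)R$. By \eqref{eq:lower},
$$
\tilde\f-\psi\le-\frac{\chi}{k}+C_k,\qquad\chi=\frac2r\log|J|-C\ell ,
$$
where $\chi$ is a fixed quasi-psh function on $Y$. The Chern-Levine-Nirenberg inequality bounds $\int(-\chi)(dd^c\psi)^n$ by $C(1+\sup|\psi-p_k\ell|)$. By \eqref{eq:concave},
\begin{equation}\label{eq:energypsi}
-E(\psi)\le(1+C/k)R+C_k .
\end{equation}

\smallskip
\noindent\emph{Step 3: polynomial growth.}
The matrices $\mathbf g$ with $\psi_\mathbf g\in\cH_{p_k}$ form a semialgebraic set. Let $\mathrm{Ch}$ be the Chow form of $Y$ in the embedding given by $\mathbf s$. By \cite{Zha96},
$$
(n+1)k^{n+1}E(\psi_\mathbf g)=\log\|\mathbf g\cdot\mathrm{Ch}\|^2+O_k(1).
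$$
So for rational $\beta$, the function $\exp(\beta E(\psi_\mathbf g))$ is comparable to a semialgebraic function $\mathcal E_\beta(\mathbf g)$.

Write $\mu=f\omega^n$, and fix a rational $q_1>1$. Since $f\in L^{1+\e}(Q,\omega^n)$ for some $\e>0$, there is a rational $q>1$ with $\|hf\|_{L^q(\omega^n)}\le C\|h\|_{L^{q_1}(\mu)}$ for all $h$ supported in $Q$. Apply Lemma \ref{lem:tame} to $\mathbf 1_{Q_\delta}e^{-\kappa\psi_\mathbf g}f$. We obtain a semialgebraic function $\mathcal N$ with
$$
C^{-1}\int_{Q_\delta}e^{-\kappa\psi_\mathbf g}d\mu\le\mathcal N(\mathbf g,\delta)\le C\Big(\int_{Q_\delta}e^{-q_1\kappa\psi_\mathbf g}d\mu\Big)^{1/q_1}.
$$

Apply $(S_{i-1})$ to the compact set $Q_\delta$ and to $q_1\kappa\psi_\mathbf g\in\cH_{q_1\kappa p_k}$. For any rational $\beta\ge q_1^n\kappa^{n+1}/\Lambda_{i-1}$, it shows that $\sup_\mathbf g\mathcal N(\mathbf g,\delta)\mathcal E_\beta(\mathbf g)$ is finite for each $\delta$. This supremum is a semialgebraic function of $\delta$, so it is $O(\delta^{-A})$ as $\delta\to0$. Since $Q_\delta$ decreases as $\delta$ increases, we get for all $\delta\le1$
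$$
\int_{Q_\delta}e^{-\kappa\psi}d\mu\le C_k\,\delta^{-A}\exp(-\beta E(\psi)).
$$

Finally, $\Lambda_{i-1}>\Lambda$. So we can choose $k$, $q_1$ and $\beta$ with $\beta(1+C/k)<1/\Lambda$. We conclude by \eqref{eq:holder} and \eqref{eq:energypsi}.
\end{proof}

\subsection{Proof of Theorem C}

If $i=1$, then $Q_\delta$ is empty and Proposition \ref{prop:near} gives $(S_1)$. If $i>1$, choose $a>0$ with $aA+1/\Lambda'\le1/\Lambda$. Adding the estimates of Propositions \ref{prop:near} and \ref{prop:far} for $\delta=e^{-aR}$ gives $(S_i)$. \qed

\section{Inequalities on domains}

\subsection{Subextension}

We return to the setting of the introduction. Write $X=Y\cap\C^N$ with $Y$ normal and projective. Set $\Lambda=(\frac{n+1}n\alpha)^n$, and fix $p$ such that Theorem C holds for $Q=\overline\Omega$.

Let $w\in C^0(\overline\Omega)$ satisfy $w\ge p\ell$ on $\partial\Omega$. We denote by $\hat w$ the largest element of $\cH_p$ lying below $w$ in $\Omega$. By Theorem C,
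\begin{equation}\label{eq:sub}
\int_\Omega e^{-w}d\mu\le C\exp(-E(\hat w)/\Lambda).
\end{equation}

\begin{lem}\label{lem:sub}
Let $w\le w'$ be two such functions. Assume that $w$ is psh in an open set $U\subset\Omega$ containing $\Omega\cap\{w<w'\}$. Then
$$
E(\hat w')-E(\hat w)\le\int_U(w'-w)(dd^cw)^n .
$$
\end{lem}

\begin{proof}
By \eqref{eq:concave}, the left-hand side is at most $\int(\hat w'-\hat w)(dd^c\hat w)^n$. The function $\hat w$ is the envelope of a continuous obstacle, equal to $\min(w,p\ell)$ in $\Omega$ and to $p\ell$ elsewhere. So its Monge-Amp\`ere measure is carried by the contact set.

On the contact set, $\hat w'-\hat w$ vanishes outside $U\cap\{\hat w=w\}$. On $U\cap\{\hat w=w\}$ we have $\hat w'-\hat w\le w'-w$. We also have $(dd^c\hat w)^n\le(dd^cw)^n$ there, because $\hat w\le w$ are psh in $U$.
\end{proof}

\subsection{Proof of Theorem A}

Let $\gamma=\Lambda^{1/n}$, and let $\f\in\mathcal T(\Omega)$ have finite energy. Put $b=\sup_{\Omega}(p\ell-\gamma\f_0)$ and
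$$
w_t=b+\gamma\big((1-t)\f_0+t\f\big).
$$
Then $\hat w_0=p\ell$. Apply Lemma \ref{lem:sub} along finer and finer subdivisions of $[0,1]$. This gives
$$
-E(\hat w_1)\le\int_0^1\!\!\int_\Omega\gamma(\f_0-\f)(dd^cw_t)^n\,dt=-\gamma^{n+1}E_\Omega(\f).
$$
Since $\gamma^{n+1}/\Lambda=\gamma$, inequality \eqref{eq:sub} is $(MT_\gamma)$.

For sharpness we follow \cite{GT25}. Let $x\in\Omega$, and let $\mathfrak a$ be an ideal supported at $x$, with multiplicity $e(\mathfrak a)$ and log canonical threshold $c$. Choose global generators $f_j$ with $G_0=\log\sum|f_j|^2<0$ on $\overline\Omega$. Let $\rho$ be a psh defining function of $\Omega$. For $B$ large, the function $G$ equal to $G_0$ in a small ball around $x$ and to $\max(G_0,B\rho)$ elsewhere is psh. It has finite Monge-Amp\`ere mass, and mass $e(\mathfrak a)$ at $x$.

As $t\to\infty$, we thus have
$$
-E_\Omega(\lambda\max(G,-t))=\frac{\lambda^{n+1}}{n+1}\big(e(\mathfrak a)+o(1)\big)t .
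$$
On the other hand, $\mu(G<-t)\ge e^{-(c+o(1))t}$ along a sequence $t\to\infty$. So $(MT_\gamma)$ forces $\lambda-c/\gamma\le\lambda^{n+1}e(\mathfrak a)/(n+1)$. Taking $\lambda=e(\mathfrak a)^{-1/n}$ gives $\gamma\le\frac{n+1}nc\,e(\mathfrak a)^{1/n}$. The infimum of $c^ne(\mathfrak a)$ over $\mathfrak a$ is $\hvol(X,x)$ by \cite{Liu18}. \qed

\smallskip
The same argument shows that, for $Q=Y$, the constant $\Lambda$ in Theorem C cannot be increased.

\subsection{Proof of Theorem B}

As in \cite{DWWZ26}, we treat successive sublevel sets one at a time and then apply Moser's lemma. We may assume $t<\sup|\f|$. Then $0<m<\infty$ on $(0,t]$, by the comparison principle.

Choose $0<t_0<\dots<t_k=t$, and set
$$
\delta_i=t_i-t_{i-1},\qquad a_i=\big(\Lambda/m(t_{i-1})\big)^{1/n},\qquad\chi_i=\max\big(\min(\f+t_{i-1},0),-\delta_i\big).
$$
Start from the constant $b=\sup_\Omega p\ell$. For $i=1,\dots,k$ in turn, add $s\chi_i$, with $s$ going from $0$ to $a_i$.

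During the $i$-th stage the function changes only in $U=\{\f<-t_{i-1}\}$. There it equals $s\max(\f,-t_i)$ plus a constant, and its Monge-Amp\`ere mass in $U$ is $s^nm(t_{i-1})$ by Stokes' theorem. For $w=b+\sum a_i\chi_i$, Lemma \ref{lem:sub} therefore gives
$$
-E(\hat w)\le\frac1{n+1}\sum\delta_ia_i^{n+1}m(t_{i-1})=\frac\Lambda{n+1}\sum a_i\delta_i .
$$
On $\{\f<-t\}$ we have $w=b-\sum a_i\delta_i$. So \eqref{eq:sub} yields
$$
\mu(\f<-t)\le C\exp\Big(-\frac n{n+1}\sum a_i\delta_i\Big)=C\exp\Big(-\alpha\sum\delta_i\,m(t_{i-1})^{-1/n}\Big).
$$
Refining the subdivision and letting $t_0\to0$ proves the first assertion. Item (ii) follows by integration, since then $m\le1$.

For (i), let $y\mapsto t(y)$ be the inverse of $t\mapsto\alpha\int_0^tm^{-1/n}$, extended by the constant $\sup|\f|$. Set $h=(\alpha^n/I)^{1/(n+1)}\,t(y)$. Then $h(0)=0$, and
$$
\int_0^\infty(h')^{n+1}dy=I^{-1}\int_0^\infty m(t)\,dt=1 .
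$$
By Moser's lemma \cite{Mos71}, such a function satisfies $\int_0^\infty\exp(h^{1+1/n}-y)\,dy\le C_n$. Since $\mu(|\f|>t(y))\le Ce^{-y}$, the layer cake formula gives (i). \qed

\end{document}
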